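\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Smooth Gevrey asymptotic motions and the converse of the Lagrange--Dirichlet theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a smooth mechanical system with any number of degrees of freedom near an equilibrium. We prove that, if some finite jet of the potential rules out a local minimum, then some motion tends to the equilibrium, which is therefore unstable. No weaker condition on the Taylor series forces instability. For analytic systems, this proves Kozlov's conjecture that every equilibrium which is not a local minimum is the limit of a motion. In that case, we find such a motion in each negative region of the potential adjacent to the equilibrium, and it runs along a smooth Gevrey arc.
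\end{abstract}

\noindent Keywords: Lagrange--Dirichlet theorem, instability, asymptotic motions, Hahn series, flat remainders, Gevrey classes.

\section{Introduction}

Let $g$ be a Riemannian metric and $U$ a real function, both smooth (that is, $C^\infty$) on a ball centered at the origin of $\R^n$. The motions of the mechanical system with kinetic energy $\frac12|\dot x|_g^2$ and potential $U$ are the solutions of
\begin{equation}\label{newton}
\nabla_{\dot x}\dot x=-\operatorname{grad}_gU(x).
\end{equation}
We always assume that $U(0)=0$ and $dU(0)=0$, so that $(x,\dot x)=(0,0)$ is an equilibrium. The system is called analytic if $g$ and $U$ are. The basic stability criterion is the following.

\begin{theo}[Lagrange--Dirichlet]
If $0$ is a strict local minimum of $U$, then the equilibrium is Lyapunov stable.
\end{theo}

Is the equilibrium unstable when $0$ is not a local minimum? The Painlev\'e--Wintner example $U(x)=e^{-1/x^2}\cos(1/x)$ shows that some hypothesis is needed. For analytic systems, the question goes back to Lyapunov; for isolated critical points, it is Problem 1971-4 in Arnold's list \cite{Arn}. Kozlov \cite{Koz82} made a stronger conjecture: \emph{if the system is analytic and $0$ is not a local minimum of $U$, then some nonconstant motion tends to the equilibrium as $t\to+\infty$.} Reversing time in such a motion gives instability.

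Lyapunov treated the case where the Hessian of $U$ has a negative eigenvalue. Strict local maxima are handled by variational methods \cite{Hag,BK}. In arbitrary dimension, the main result on Kozlov's conjecture is the following.

\begin{theo}[Kozlov--Palamodov \cite{KP}, Kozlov \cite{Koz86}]\label{kozlov}
Assume that the system is analytic, and write $U=U_2+U_j+U_{j+1}+\cdots$, where $j\geq3$ and $U_i$ is homogeneous of degree $i$. If $U_2\geq0$ and $U_j$ takes a negative value on $\{U_2=0\}$, then some nonconstant motion tends to the equilibrium.
\end{theo}

Versions with finite smoothness are in \cite{MN,Tal90}; see also the book \cite{KF}. For $n=2$, the analytic problem was solved by Palamodov \cite{Pal77} and Taliaferro \cite{Tal80}. Still for $n=2$, Garcia and Tal \cite{GT} obtained an asymptotic motion whenever a finite jet of $U$ rules out a minimum.

For analytic systems in any dimension, Palamodov \cite{Pal95,Pal20} has published an argument for instability, based on resolution of singularities and a function of Chetaev type. Later work \cite{Bur} still treats the general statement as a conjecture. We do not use these papers. An argument of that type does not by itself produce a motion tending to a non-isolated equilibrium, and it does not describe the escaping motions.

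The difficulty is that $\{U<0\}$ may be a very thin neighborhood of a singular set, as for $U=(x_2^2-x_1^2x_3)^2-x_1^{8}$. The lowest order terms of (\ref{newton}) then provide no approximate solution to start from. {\bf We prove Kozlov's conjecture in every dimension, and we show that analyticity is needed only to exclude flat behavior of the potential.}

\subsection{Definitions}

\begin{defi}
An {\bf asymptotic motion} is a nonconstant solution of (\ref{newton}), defined for $t\geq0$, such that $(x(t),\dot x(t))\to(0,0)$ as $t\to+\infty$.
\end{defi}

\begin{defi}
The potential $U$ is {\bf negative at finite order} on a set $\Omega$ if there are an integer $\ell\geq2$ and nonzero points $x_j\in\Omega$ tending to $0$ such that $U(x_j)\leq-|x_j|^\ell$. We omit $\Omega$ when it is the whole set $\{U<0\}$.
\end{defi}

This notion does not depend on the coordinates. The potential is negative at finite order exactly when, for some $r$, no smooth function with the same $r$-jet has a local minimum at $0$. For the ``if'' part, consider $U+|x|^{2r+2}$.

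\begin{defi}
A smooth function $f$ on a compact interval is {\bf $\beta$-Gevrey} if $\sup|f^{(j)}|\leq C^{j+1}j!^{\beta}$ for some $C$ and all $j$. It is {\bf Gevrey} if this holds for some $\beta\geq1$.
\end{defi}

\subsection{Statements}

\begin{theo}\label{main-smooth}
Let $g$ and $U$ be smooth. Let $\Omega$ be a union of connected components of $\{U<0\}$ on which $U$ is negative at finite order. Then $\Omega$ contains an asymptotic motion, and so the equilibrium is unstable. The trajectory of this motion is $\gamma((0,\tau_0])$, where $\gamma:[0,\tau_0]\to\R^n$ is smooth, $\gamma(0)=0$, and the Taylor series of $\gamma$ at $0$ is not zero.
\end{theo}

\begin{theo}\label{main-analytic}
Let $g$ and $U$ be analytic, and assume that $0$ is not a local minimum of $U$. Then there is an asymptotic motion. More precisely, there is one in each connected component of $\{U<0\}$ whose closure contains $0$, and the arc $\gamma$ can be chosen Gevrey.
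\end{theo}

The critical point need not be isolated. The first corollary shows that the hypothesis of Theorem \ref{main-smooth} is optimal among conditions on the Taylor series.

\begin{coro}
For any smooth $g$ and $U$, the following are equivalent:
\begin{enumerate}
\item $U$ is negative at finite order;
\item the equilibrium is unstable for every smooth potential having the same Taylor series as $U$ at $0$.
\end{enumerate}
\end{coro}

\begin{proof}
The first condition depends only on the Taylor series, so it implies the second by Theorem \ref{main-smooth}. Suppose that it fails. Then the numbers $a_j=2^{-j^2}+\max_{|x|\leq2^{1-j}}(-U)$, defined for large $j$, decrease faster than any power of $2^{-j}$. Let $\chi\geq0$ be smooth, compactly supported in $\R^n\setminus\{0\}$, and equal to $1$ for $1\leq|x|\leq2$. The potential $U+\sum_ja_j\chi(2^jx)$ is smooth and has the same Taylor series as $U$. It has a strict local minimum at $0$, so its equilibrium is stable.
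\end{proof}

\begin{coro}
Let $g$ be smooth. Assume that $U$ is analytic with an isolated critical point at $0$, or smooth with finite Milnor number at $0$. Then the equilibrium is stable if and only if $0$ is a strict local minimum of $U$.
\end{coro}

\begin{proof}
In the second case, finite determinacy gives smooth coordinates in which $U$ is a polynomial with an isolated critical point. So it is enough to treat the first case. A local minimum is then strict. If $0$ is not a local minimum, the curve selection lemma gives an analytic arc issuing from $0$ on which $U<0$. Hence $U$ is negative at finite order.
\end{proof}

We prove nothing about local minima which are not strict; see \cite{BP} for that question.

\subsection{Idea of the proof}

We use the scheme by which Stolovitch \cite{Sto} constructs smooth Gevrey normal forms. One first solves the problem with formal series. One then realizes the formal solution by a smooth, or Gevrey, function, which leaves a flat error. Finally, one removes this error by integrating the linearized equation in one direction on its contracting part and in the other direction on its expanding part.

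Here the unknown is a curve issuing from the origin, and it must be a geodesic of the Jacobi metric $-Ug$. For singular ordinary differential equations, the passage from a formal solution to a true one is due to Kuznetsov \cite{Kuz} in the smooth case and to Ramis and Sibuya \cite{RS} for Gevrey asymptotics. It was already used for Theorem \ref{kozlov}. We give a proof of the version we need in Sections \ref{sec-linear} and \ref{sec-flat}.

The new point is the existence of the formal solution. We start from the curve along which $U$ is smallest on the spheres $|x|=s$; Moussu \cite{Mou} also starts from an extremal direction to find separatrices of gradients. We then work in an ordered field of series in $s$. There, inertia acts on a correction of size $s^\mu$ as multiplication by a positive number $c(\mu)$, up to smaller terms. So the correction can be found by \emph{minimizing} the potential plus a quadratic penalty with coefficient $c(\mu)$, as in Moreau's proximal map \cite{Mor}. Since {\bf $c(\mu)$ increases with $\mu$}, the minimality obtained at one scale confines the minimizers at all finer scales. No nondegeneracy condition and no resolution of singularities is needed.

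This process may be transfinite, and it yields a Hahn series. An auxiliary polynomial argument, of the kind used in transcendence theory, then shows that this series is a Puiseux series. The standard facts that we use are stated in Appendix \ref{app}.

\section{Formal asymptotic motions}

We assume the hypotheses of Theorem \ref{main-smooth}. The case $n=1$ is immediate, so let $n\geq2$. We use normal coordinates of $g$ at $0$; they are analytic if $g$ is.

\subsection{The equation of the trajectories}\label{sec-eq}

Let $\ell$ and $x_j\in\Omega$ be as in the definition, and let $P$ be the Taylor polynomial of $U$ of degree $2\ell$. For $\rho$ small, the semialgebraic set
$$\{x:\ 0<|x|\leq\rho,\ P(x)\leq-|x|^{2\ell}\}$$
lies in $\{U<0\}$ and contains $x_j$ for large $j$. It has finitely many connected components. Let $\cA$ be the union of those contained in $\Omega$. Then $\cA$ is semialgebraic, its intersection with each sphere $|x|=s$ is compact, and
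\begin{equation}\label{open}
\{x\in\cA:\ |x|<\rho,\ P(x)<-|x|^{2\ell}\}\quad\text{is open in }\R^n.
\end{equation}
The set of radii $s$ for which $\cA$ meets the sphere $|x|=s$ is semialgebraic and accumulates at $0$. It therefore contains all small $s>0$. Choose a semialgebraic curve $x_*(s)$ such that $x_*(s)$ minimizes $P$ on $\cA\cap\{|x|=s\}$. Since $P(x_j)\leq-\frac12|x_j|^\ell$ for large $j$, we have
$$P(x_*(s))=-as^k(1+o(1)),\qquad a>0,\quad k\in\Q,\quad 2\leq k\leq\ell.$$
After a rotation, $x_*(s)/s$ tends to $(1,0,\dots,0)$. We use polar coordinates
$$x=s\,\sigma(y),\qquad\sigma(y)=\big(\sqrt{1-|y|^2},\,y\big),\qquad y\in\R^{n-1}.$$
Thus $x_*(s)=s\sigma(y_*(s))$, where $y_*$ is a convergent Puiseux series with $y_*(0)=0$.

By Gauss's lemma, $g=ds^2+s^2h(s,y)$, where the matrix $h$ is smooth near $(0,0)$ and $h(0,0)=\mathrm{Id}$. Set
$$\theta=s\frac{d}{ds},\qquad V(s,y)=-U(s\sigma(y)),\qquad\omega(s,y,p)=\sqrt{1+\langle h(s,y)p,p\rangle}.$$
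In the metric $-Ug$, a curve $y=y(s)$ has length $\int s\sqrt V\,\omega(s,y,\theta y)\,ds/s$. It is an unparametrized geodesic if and only if it satisfies the Euler--Lagrange equation of this integral, namely
\begin{equation}\label{EL}
2V\big(\theta(\omega_p)+\omega_p-\omega_y\big)+\theta(V)\,\omega_p=\omega\,V_y.
\end{equation}
Here subscripts denote gradients, the functions are evaluated at $(s,y,\theta y)$, and $\theta$ is the total derivative. Since $\omega_{pp}(0)=\mathrm{Id}$, we can solve (\ref{EL}) for $V\theta^2y$. With $Y=(y,\theta y)$, we obtain a system which is equivalent to (\ref{EL}) when $V\neq0$:
\begin{equation}\label{system}
V(s,y)\,\theta Y=G(s,Y).
\end{equation}
The map $G$ is smooth near the origin, and analytic if $g$ and $U$ are.

\subsection{A solution in the field of Hahn series}

Let $\K$ be the field of series $f=\sum_{\mu\in\Q}f_\mu s^\mu$ with real coefficients and well-ordered support. It is real closed, and $s$ is a positive infinitesimal. Let $v(f)$ be the least exponent of $f$, with $v(0)=+\infty$. For a vector, $v$ is the minimum over the components. Let $\m=\{f:v(f)>0\}$ be the set of infinitesimals, and put $\theta f=\sum\mu f_\mu s^\mu$.

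A smooth germ is evaluated at infinitesimal arguments through its Taylor series. A real semialgebraic set and its extension to $\K$ are denoted by the same letter.

\begin{prop}\label{hahn}
Equation (\ref{EL}) has a solution $\xi\in\m^{n-1}$ such that $V(s,\xi)\in as^k(1+\m)$ and $s\sigma(\xi)$ is an interior point of $\cA$.
\end{prop}

We first rewrite the equation. For $y\in\m^{n-1}$ and $u\in\m$, set
\begin{align*}
W(y)&=1-\frac{V(s,y)}{as^k},\\
T(y,u)&=\frac1\omega\Big[2(1-u)\big(\theta(\omega_p)+\omega_p-\omega_y\big)+\big(k(1-u)-\theta u\big)\omega_p\Big].
\end{align*}
When $W(y)\in\m$, equation (\ref{EL}) reads $E(y)=0$, where
$$E(y):=\nabla W(y)+T(y,W(y)).$$
Define $c(\mu)=2\mu^2+(k+2)\mu$. This function is strictly increasing on $[0,+\infty)$.

\begin{lemm}\label{inertia}
The map $T$ takes its values in $\m^{n-1}$. If $\mu>0$ is real, $v(y-y')\geq\mu$ and $v(u-u')\geq\mu$, then
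$$v\big(T(y,u)-T(y',u')-c(\mu)(y-y')\big)>\mu.$$
\end{lemm}

\begin{proof}
The series $\omega-1$, $\omega_p-p$ and $\omega_y$ have order at least $2$ in $(s,y,p)$. Hence
$$T(y,u)=c(\theta)y+F(s,y,\theta y,\theta^2y,u,\theta u),$$
where $F$ is a formal power series of order at least $2$. The difference of the two values of $F$ is a combination of the differences of the arguments, with coefficients in $\m$. As $\theta$ does not decrease $v$, this difference has valuation $>\mu$. Finally, $c(\theta)-c(\mu)$ kills the term of exponent $\mu$ in $y-y'$, if there is one.
\end{proof}

Let $W_*(y)=1+P(s\sigma(y))/(as^k)$. Then $W-W_*$ is the product of $s^{2\ell+1-k}$ by a formal power series in $(s,y)$. We have $W_*(y_*)\in\m$. By (\ref{open}) and the minimality of $x_*$, we also have $\nabla W_*(y_*)=0$. Therefore $W(y_*)$ and $E(y_*)$ are infinitesimal.

Fix a rational number $\delta\in(0,1)$ smaller than $v(y_*)$ and $v(E(y_*))$, and set
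$$D=\{y\in\K^{n-1}:\ |y|\leq s^\delta,\ s\sigma(y)\in\cA\}.$$
By the transfer principle, $D$ is a closed and bounded semialgebraic set, and $y_*$ minimizes $W_*$ on $D$. If $W(y)\in\m$, then $P(s\sigma(y))\in-as^k(1+\m)$, and this is less than $-s^{2\ell}$. So (\ref{open}) gives
\begin{equation}\label{interior}
\begin{gathered}
\text{if }y\in D,\ v(y)>\delta\text{ and }W(y)\in\m,\text{ then}\\
s\sigma(y)\text{ is interior to }\cA\text{ and }y\text{ is interior to }D.
\end{gathered}
\end{equation}

\begin{defi}
Let $b\geq0$ be real. A function $f$ is {\bf $b$-supported} at $y\in D$ if, for every real $b'>b$ and every $z\in D$,
$$f(z)\geq f(y)+\langle\nabla f(y),z-y\rangle-\tfrac{b'}2|z-y|^2.$$
A pair $(y,\mu)$, with $y\in D$ and $\mu\geq\delta$ real, is {\bf admissible} if
$$v(y)>\delta,\qquad W(y)\in\m,\qquad v(E(y))>\mu,$$
and $W$ is $c(\mu)$-supported at $y$.
\end{defi}

Let $W_N$ be obtained from $W$ by truncating the Taylor series of $V$ at total degree $N$ in $(s,y)$. It is a polynomial in $y$ with coefficients in $\K$.

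\begin{lemm}\label{support}
\begin{enumerate}
\item Let $\nu>0$ and $(N-1)\delta-k>\nu$. On $D$, the function $W-W_N$ and its gradient have valuation $>\nu$. Moreover, $W$ is $b$-supported at a point if and only if $W_N$ is.
\item The pair $(y_*,\delta)$ is admissible.
\item Assume that $W$ is $b$-supported at $y$ and at $z$, and that $\nabla W(y)$ and $\nabla W(z)$ are infinitesimal. Then $v(W(z)-W(y))\geq v(z-y)$.
\end{enumerate}
\end{lemm}

\begin{proof}
The function $f=W-W_N$ is $s^{-k}$ times a power series of order $>N$, and on $D$ all its arguments have valuation at least $\delta$. This gives the first two estimates. By Taylor's formula,
$$|f(z)-f(y)-\langle\nabla f(y),z-y\rangle|\leq\ep|z-y|^2$$
for all $y,z\in D$ and every real $\ep>0$. This proves (1).

The last inequality also holds for $f=W-W_*$. Since $W_*$ is $0$-supported at $y_*$, so is $W$, and (2) follows.

In (3), the two support inequalities give
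$$|W(z)-W(y)|\leq\big(|\nabla W(y)|+|\nabla W(z)|+(b+1)|z-y|\big)\,|z-y|,$$
and the first factor is infinitesimal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hahn}]
For admissible pairs, write $(y,\mu)\prec(y',\mu')$ if $\mu<\mu'$ and $v(y'-y)>\mu$. This is a strict partial order. Let $\cC$ be a maximal chain containing $(y_*,\delta)$, and let $\nu\leq+\infty$ be the supremum of the numbers $\mu$ occurring in $\cC$.

If $(y,\mu)$ is admissible, then so is $(y,\mu')$ for $\mu<\mu'<v(E(y))$. Hence $\cC$ has no largest element, and $\mu<\nu$ for all $(y,\mu)\in\cC$.

For an admissible pair, $\nabla W(y)=E(y)-T(y,W(y))$ is infinitesimal. If $(y,\mu)\prec(y',\mu')$, then $y$ and $y'$ have the same terms of exponent $\leq\mu$. By Lemma \ref{support}(3), so do $W(y)$ and $W(y')$. Collecting these terms along $\cC$, we get series $\xi$ and $u$ such that
\begin{equation}\label{limit}
v(\xi-y)>\mu,\qquad v(u-W(y))>\mu\qquad\text{for all }(y,\mu)\in\cC.
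\end{equation}
Their supports are unions of well-ordered initial segments, so $\xi\in\m^{n-1}$ and $u\in\m$.

We claim that $\nu=+\infty$. Suppose that $\nu$ is finite, and choose $N$ as in Lemma \ref{support}(1). The polynomial
$$J(z)=W_N(z)+\langle T(\xi,u),z\rangle+\tfrac12c(\nu)|z-\xi|^2$$
attains its minimum on $D$ at some point $z$. We show that $(z,\nu)$ is admissible and lies above the whole chain.

\smallskip
\emph{Location of the minimizer.} Let $(y,\mu)\in\cC$, and choose a real $b$ with $c(\mu)<b<c(\nu)$. Since $W_N$ is $c(\mu)$-supported at $y$,
\begin{equation}\label{key}
0\geq J(z)-J(y)\geq\langle\nabla J(y),z-y\rangle+\tfrac12\big(c(\nu)-b\big)|z-y|^2.
\end{equation}
Now
$$\nabla J(y)=E(y)+\nabla(W_N-W)(y)+\big[T(\xi,u)-T(y,W(y))\big]+c(\nu)(y-\xi).$$
Each of the four terms has valuation $>\mu$, by admissibility, Lemma \ref{support}(1), Lemma \ref{inertia} and (\ref{limit}). As $c(\nu)-b$ is a positive \emph{real} number, (\ref{key}) and the Cauchy--Schwarz inequality give
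\begin{equation}\label{close}
v(z-y)>\mu\qquad\text{for all }(y,\mu)\in\cC.
\end{equation}
It follows that $v(z)>\delta$ and $v(z-\xi)\geq\nu$. By (\ref{key}), $J(z)-J(y)$ is infinitesimal. Hence so are $W_N(z)-W_N(y)$ and $W(z)$. By (\ref{interior}), $z$ is interior to $D$.

\smallskip
\emph{Admissibility.} We now have $\nabla J(z)=0$, that is,
\begin{equation}\label{critical}
\nabla W_N(z)=-T(\xi,u)-c(\nu)(z-\xi).
\end{equation}
In particular, $\nabla W(z)$ is infinitesimal. In view of (\ref{critical}), the inequality $J(z')\geq J(z)$, for $z'\in D$, reads
$$W_N(z')\geq W_N(z)+\langle\nabla W_N(z),z'-z\rangle-\tfrac12c(\nu)|z'-z|^2.$$
So $W$ is $c(\nu)$-supported at $z$. By Lemma \ref{support}(3) and (\ref{close}), we have $v(W(z)-W(y))>\mu$ for all $(y,\mu)\in\cC$. Hence $v(W(z)-u)\geq\nu$. Finally, (\ref{critical}) gives
$$E(z)=\nabla(W-W_N)(z)+\big[T(z,W(z))-T(\xi,u)-c(\nu)(z-\xi)\big].$$
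By Lemmas \ref{support}(1) and \ref{inertia}, this has valuation $>\nu$. Thus $(z,\nu)$ is admissible. By (\ref{close}), it lies above $\cC$, which contradicts maximality.

\smallskip
So $\nu=+\infty$. By (\ref{limit}), $\xi$ is then a limit of points of $D$ in the order topology. Hence $\xi\in D$, and $v(\xi)>\delta$. For $(y,\mu)\in\cC$ with $\mu>k$, both $W(\xi)-W(y)$ and $\nabla W(\xi)-\nabla W(y)$ have valuation $>\mu-k$. Therefore $W(\xi)\in\m$ and $v(E(\xi))>\mu-k$. Since $\mu$ is arbitrarily large, $E(\xi)=0$. The last assertion follows from (\ref{interior}).
\end{proof}

\subsection{The solution is a Puiseux series}

Finiteness properties of the exponents are classical for series solving scalar algebraic differential equations; see Grigoriev and Singer \cite{GS}. We need a statement for systems whose coefficients are only formal series.

\begin{prop}\label{puiseux}
Let $\Delta$ and $G=(G_1,\dots,G_d)$ be real formal power series in $1+d$ variables. Let $Y\in\m^d$ satisfy
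$$\Delta(s,Y)\,\theta Y=G(s,Y),\qquad\Delta(s,Y)\neq0.$$
Then $Y\in\R[[s^{1/q}]]^d$ for some integer $q\geq1$.
\end{prop}

We shall use the following remark twice. Let $a_0,\dots,a_d\in\K$ be not all zero. Let $b=\min v(a_j)$, and let $a_{j,b}$ be the coefficient of $s^b$ in $a_j$. Then
\begin{equation}\label{indicial}
v\Big(\sum_ja_j\theta^jf\Big)=b+v(f),
\end{equation}
unless $v(f)$ is one of the finitely many roots of the polynomial $\sum_ja_{j,b}\mu^j$.

\begin{lemm}\label{liouville}
Let $f\in\m$. Assume that its first exponents form an infinite sequence $\mu_1<\mu_2<\cdots$ with a finite limit $\lambda$. Then, for every nonzero $F\in\R[s,X_0,\dots,X_d]$ of total degree at most $M$,
$$v\big(F(s,f,\theta f,\dots,\theta^df)\big)\leq(1+\lambda)M.$$
\end{lemm}

\begin{proof}
Write $F[f]=F(s,f,\dots,\theta^df)$. For each multi-index $\alpha$, put
$$w_\alpha=v\big((\partial_X^\alpha F)[f]\big)+|\alpha|\lambda,\qquad w=\min_\alpha w_\alpha.$$
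Some $\partial_X^\alpha F$ is a nonzero polynomial in $s$ alone, so $w\leq(1+\lambda)M$. Choose $\alpha$ with $w_\alpha=w$ and $|\alpha|$ maximal. It suffices to prove that $\alpha=0$.

Otherwise, remove one derivative from $\partial_X^\alpha F$ and call the result $H$. Put $b=w-|\alpha|\lambda$. By the choice of $\alpha$,
$$v(H[f])\geq b+\lambda,\qquad\min_jv\big((\partial_{X_j}H)[f]\big)=b,$$
$$v\big((\partial_X^{\alpha'}H)[f]\big)+|\alpha'|\lambda>b+\lambda\qquad\text{for }|\alpha'|\geq2.$$
In particular, $b$ is rational. Let $f_i$ be the sum of the first $i-1$ terms of $f$, so that $v(f_i-f)=\mu_i$. Expand $H[f_i]$ by Taylor's formula at $f$. For large $i$, the constant term and the terms of degree at least $2$ have valuation at least $b+\lambda$. By (\ref{indicial}), the linear term has valuation $b+\mu_i$. Hence $v(H[f_i])=b+\mu_i$, and therefore
$$\mu_i\in\Z+\Z b+\Z\mu_1+\cdots+\Z\mu_{i-1}\qquad\text{for all large }i.$$
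All the $\mu_i$ thus lie in a finitely generated subgroup of $\Q$. Such a group is discrete, which contradicts $\mu_i\to\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{puiseux}]
Let $\kappa=v(\Delta(s,Y))$ and $\ep=\min(1,v(Y))>0$.

\smallskip
\emph{The exponents do not accumulate.} Suppose that a component $f$ of $Y$ has infinitely many exponents below some bound. Then Lemma \ref{liouville} applies to $f$. Differentiating the system, we find formal power series $H_j$ such that
$$\theta^jf=H_j(s,Y)/\Delta(s,Y)^{2j}.$$
So, for $F$ of degree at most $M$,
$$\Delta(s,Y)^{2dM}F[f]=H_F(s,Y),$$
where $H_F$ is a formal power series in $d+1$ variables which depends linearly on $F$.

Fix an integer $C$ with $C\ep-2d\kappa>1+\lambda$. The polynomials $F$ form a space of dimension $\binom{M+d+2}{d+2}$. Requiring $H_F$ to have order at least $CM$ imposes $\binom{CM+d}{d+1}=O(M^{d+1})$ linear conditions. For large $M$, some $F\neq0$ satisfies them. Then
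$$v(F[f])\geq(C\ep-2d\kappa)M>(1+\lambda)M,$$
which contradicts the lemma.

\smallskip
\emph{A linear estimate.} Let $A$ be the Jacobian matrix of $G/\Delta$ with respect to the last $d$ variables, evaluated at $(s,Y)$. Let $L=\theta-A$. We claim that there is a real $C_1$ such that
\begin{equation}\label{linear-formal}
v(L\eta)\leq v(\eta)+C_1\qquad\text{for all }\eta\in\K^d\text{ with }v(\eta)\geq C_1.
\end{equation}
By induction, $\theta^j\eta=A_j\eta+\sum_{r<j}B_{jr}\theta^r(L\eta)$, with matrices over $\K$ that do not depend on $\eta$. For each $i$, the $i$-th rows of $A_0,\dots,A_d$ are linearly dependent over $\K$. Hence a fixed nontrivial combination $\sum_ja_j\theta^j\eta_i$ equals a fixed combination of the components of the $\theta^r(L\eta)$. The valuation of the latter is at least $v(L\eta)$ minus a constant. Choosing $i$ with $v(\eta_i)=v(\eta)$ and applying (\ref{indicial}), we get (\ref{linear-formal}).

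\smallskip
\emph{The denominators are bounded.} We may assume $C_1>0$. Let $q$ be a common denominator of the finitely many exponents of $Y$ that are at most $C_1+3\kappa$. Suppose that $Y$ has an exponent outside $\frac1q\Z$, and let $\mu$ be the least one. Then $\mu>C_1+3\kappa$.

Let $Y_0$ be the sum of the terms of $Y$ of exponent $<\mu$, and let $L_0$ be the analogue of $L$ at $Y_0$. Since $v(\Delta(s,Y_0))=\kappa$, Taylor's formula gives
$$v\Big(\theta Y_0-\frac G\Delta(s,Y_0)+L_0(Y-Y_0)\Big)\geq2\mu-3\kappa,\qquad v(L-L_0)\geq\mu-3\kappa.$$
The series $\theta Y_0-(G/\Delta)(s,Y_0)$ and the coefficients of $L_0$ have their exponents in $\frac1q\Z$. Let $\eta$ be the part of $Y-Y_0$ with exponents in $\mu+\frac1q\Z$. Keeping only these exponents in the first estimate, we obtain $v(L_0\eta)\geq2\mu-3\kappa$. Therefore $v(L\eta)\geq2\mu-3\kappa>\mu+C_1$. As $v(\eta)=\mu$, this contradicts (\ref{linear-formal}).
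\end{proof}

\subsection{Proof of the main theorems \ref{main-smooth} and \ref{main-analytic}}

The following theorem is proved in Section \ref{sec-flat}.

\begin{theo}\label{flat}
Let $\Delta$ and $G$ be smooth near the origin of $\R\times\R^d$, with values in $\R$ and $\R^d$. Let $\hat Y\in(\tau\R[[\tau]])^d$ be a formal solution of
$$\Delta(\tau,Y)\,\tau\frac{dY}{d\tau}=G(\tau,Y)$$
such that the formal series $\Delta(\tau,\hat Y)$ is not zero. Then $\hat Y$ is the Taylor series of a smooth solution on some interval $[0,\tau_0]$. If $\Delta$ and $G$ are analytic, this solution can be chosen Gevrey.
\end{theo}

Let $\xi$ be given by Proposition \ref{hahn}. Then $(\xi,\theta\xi)$ solves (\ref{system}), and $V(s,\xi)\neq0$. By Proposition \ref{puiseux}, it is a formal power series in $\tau=s^{1/q}$ for some $q$. Theorem \ref{flat} gives a true solution $y$ of (\ref{EL}) which is a smooth function of $\tau\in[0,\tau_0]$, with Taylor series $\xi$. Set
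$$\gamma(\tau)=\tau^q\sigma(y(\tau)).$$

Let us check that this arc lies in $\Omega$. Since $s\sigma(\xi)$ is interior to $\cA$, there is an integer $R\geq1$ such that $s\sigma(z)\in\cA$ for all $z\in\K^{n-1}$ with $|z-\xi|\leq2s^R$. Let $\xi_R$ be the finite sum of the terms of $\xi$ of exponent at most $R$. The statement
$$|z-\xi_R(s)|\leq s^R\ \Longrightarrow\ s\sigma(z)\in\cA$$
holds over $\K$. By transfer, it holds over $\R$ for all small $s>0$. Since $y-\xi_R=o(s^R)$, we get $\gamma((0,\tau_0])\subset\cA\subset\Omega$ after decreasing $\tau_0$.

This arc is a geodesic of $-Ug$. By Maupertuis's principle, running along it towards the origin with speed $|\dot x|_g=\sqrt{-2U}$ gives a solution of (\ref{newton}). The speed is bounded below on compact subarcs, so the motion covers the whole arc, and $(x,\dot x)\to(0,0)$. By uniqueness of solutions, the equilibrium is not reached in finite time. So the motion is asymptotic.

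The solution with initial data $(x(t),-\dot x(t))$ passes through the fixed point $\gamma(\tau_0)\neq0$ of the arc. These initial data tend to $(0,0)$ as $t\to+\infty$, so the equilibrium is unstable. This proves Theorem \ref{main-smooth}.

Now assume that the system is analytic. The components of $\{U<0\}$ are semianalytic and form a locally finite family. If $0$ is not a local minimum, at least one of them has $0$ in its closure. By the curve selection lemma, $U$ is negative at finite order on each such component. The system (\ref{system}) is analytic, so $y$, and hence $\gamma$, can be chosen Gevrey. This proves Theorem \ref{main-analytic}.\qed

\begin{rem}
Along the motion, $\dot s=-\sqrt{2a}\,s^{k/2}(1+o(1))$. If $k>2$, the distance to the origin is therefore equivalent to $\big((k-2)\sqrt{a/2}\;t\big)^{-2/(k-2)}$.
\end{rem}

\section{Solution of the linearized equation with flat data}\label{sec-linear}

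From now on, $\theta=\tau\,d/d\tau$. Fix an integer $e\geq1$. A {\bf flat weight} is a function
$$w(\tau)=\exp\Big(-\int_\tau^1\nu(\tau')\frac{d\tau'}{\tau'}\Big),$$
where $\nu$ is continuous on $(0,1]$, $0<\nu(\tau)\leq\tau^{-1/(2e)}$, and $\nu(\tau)\to+\infty$ as $\tau\to0$. Such a weight is $O(\tau^N)$ for every $N$. Let $\mathcal B_{\tau_0}$ be the Banach space of continuous maps $f:(0,\tau_0]\to\C^d$ with $\|f\|=\sup|f|/w<+\infty$. We use the maximum norm on $\C^d$.

\begin{prop}\label{linear}
Let $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_d)$, where the $\lambda_j$ are complex polynomials in $\tau^{-1/e}$ without constant term. Let $B(\tau)$ be a continuous bounded matrix, and let $w$ be a flat weight. For all small $\tau_0$, there is a linear operator $\cI$ on $\mathcal B_{\tau_0}$, of norm at most $1$, such that $\cI f$ is $C^1$ and
$$(\theta-\Lambda-B)\,\cI f=f.$$
\end{prop}

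\begin{proof}
Near $0$, each $\lambda_j$ satisfies either $\re\lambda_j\leq0$, or $\re\lambda_j\geq c\tau^{-1/e}$ with $c>0$. Put $\tau_j=0$ in the first case and $\tau_j=\tau_0$ in the second. Choose $\varphi_j$ with $\theta\varphi_j=\lambda_j$, and define
$$(If)_j(\tau)=\int_{\tau_j}^\tau\exp\big(\varphi_j(\tau)-\varphi_j(\tau')\big)f_j(\tau')\frac{d\tau'}{\tau'}.$$
Let $M=2+2\sup|B|$. For $\tau_0$ small, we have $\re\lambda_j-\nu\leq-M$ on $(0,\tau_0]$ in the first case, and $\re\lambda_j-\nu\geq M$ in the second. In both cases, on the interval of integration,
$$\big|\exp(\varphi_j(\tau)-\varphi_j(\tau'))\big|\,\frac{w(\tau')}{w(\tau)}\leq\exp\big(-M|\log(\tau/\tau')|\big).$$
Hence $\|I\|\leq1/M$ and $(\theta-\Lambda)If=f$. Since $\|BI\|\leq\frac12$, we can take $\cI=I(\mathrm{Id}-BI)^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{flat}}\label{sec-flat}

Let $\kappa$ be the order of $\Delta(\tau,\hat Y)$, and let $Y_0$ be the truncation of $\hat Y$ at degree $\kappa+1$. Substitute $Y=Y_0+\tau^{\kappa+1}X$. Then $\Delta$ becomes $\tau^\kappa$ times a smooth function of $(\tau,X)$ which does not vanish at the origin. With $p=2\kappa+1$, the system takes the form
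\begin{equation}\label{prepared}
\tau^p\,\theta X=\Phi(\tau,X).
\end{equation}
Here $\Phi$ is smooth near the origin, and analytic in the analytic case. There is a formal solution $\hat X$ with $\hat X(0)=0$.

\medskip
\emph{Realization of the formal solution.} By Borel's theorem, $\hat X$ is the Taylor series of a smooth real map $X_0$. The error
$$r=\tau^{-p}\Phi(\tau,X_0)-\theta X_0$$
is flat at $0$. In the analytic case, Theorem \ref{maillet} and Proposition \ref{gevrey}(1) allow us to take $X_0$ $\beta$-Gevrey, for some $\beta>1$. Then $\tau^pr$ is $\beta$-Gevrey and flat. By Proposition \ref{gevrey}(2), $r=O(\exp(-c\tau^{-1/(\beta-1)}))$ for some $c>0$.

We look for $X=X_0+\zeta$. Equation (\ref{prepared}) becomes
\begin{equation}\label{remainder}
(\theta-A)\zeta=r+Q(\tau,\zeta),\qquad A=\tau^{-p}\Phi_X(\tau,X_0).
\end{equation}
Here $Q(\tau,0)=0$ and, for small $\zeta_1,\zeta_2$,
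$$|Q(\tau,\zeta_1)-Q(\tau,\zeta_2)|\leq C\tau^{-p}(|\zeta_1|+|\zeta_2|)|\zeta_1-\zeta_2|.$$
Apply Theorem \ref{turrittin} to the Laurent expansion of $A$, and truncate the formal transformation at a high enough order. We obtain an integer $e$ and a matrix $S(\tau)$ such that $S$ and $S^{-1}$ are $O(\tau^{-b})$ for some $b\geq0$, and
$$S^{-1}(\theta-A)S=\theta-\Lambda-B,$$
with $\Lambda$ and $B$ as in Proposition \ref{linear}.

There is a flat weight with $r=O(w^2)$. Indeed, $\log|r(\tau)|/\log\tau\to+\infty$ as $\tau\to0$. So we can choose $\nu$ nonincreasing, with $2\nu(\tau)\leq\log|r(\tau)|/\log\tau$ near $0$. Then $w(\tau)^2\geq\tau^{2\nu(\tau)}\geq|r(\tau)|$. In the analytic case, we choose instead $\nu=\tau^{-\ep}$, with $0<\ep<\min\big(\frac1{2e},\frac1{\beta-1}\big)$.

\medskip
\emph{Removal of the flat remainder.} On the unit ball of $\mathcal B_{\tau_0}$, consider the map
$$\eta\longmapsto\cI S^{-1}\big(r+Q(\tau,\re(S\eta))\big).$$
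The norm of its values and its Lipschitz constant are at most $C\sup_{(0,\tau_0]}\tau^{-3b-p}w(\tau)$. This tends to $0$ with $\tau_0$. For small $\tau_0$, the map therefore has a fixed point $\eta$. Put $\zeta=\re(S\eta)$. Then $(\theta-A)(S\eta)=r+Q(\tau,\zeta)$. Since $A$, $r$ and $Q$ are real, taking real parts shows that $\zeta$ solves (\ref{remainder}). Moreover, $\zeta=O(\tau^{-b}w)$.

\medskip
\emph{Smoothness.} The map $\zeta$ is smooth for $\tau>0$. By induction from (\ref{remainder}),
$$\zeta^{(j)}=\tau^{-j(p+1)}\Psi_j(\tau,\zeta),$$
where $\Psi_j$ is smooth and $\Psi_j(\tau,0)$ is flat. So all the derivatives of $\zeta$ are $O(\tau^N)$ for every $N$. Thus $X$ is smooth on $[0,\tau_0]$, with Taylor series $\hat X$.

\medskip
\emph{Gevrey estimates.} Assume that $\Phi$ is analytic. By Cauchy's existence theorem for (\ref{prepared}), $X$ extends holomorphically to the disc of center $\tau$ and radius $c\tau^{p+1}$, with a bound independent of the small number $\tau>0$. By Cauchy's inequalities and the choice of $w$, we have on $[\tau/2,\tau]$
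$$|\zeta^{(j)}|\leq C^{j+1}j!^\beta\tau^{-j(p+1)},\qquad|\zeta|\leq C\exp(-\tau^{-\ep}).$$
Proposition \ref{gevrey}(3) then gives
$$|\zeta^{(j)}(\tau)|\leq C_1^{j+1}j!^\beta\,\tau^{-j(p+1)}\exp\big(-\tfrac12\tau^{-\ep}\big)\leq C_2^{j+1}j!^{\beta+(p+1)/\ep}.$$
Hence $\zeta$, $X$ and $Y$ are Gevrey.\qed

\appendix
\section{Hahn series and Gevrey functions}\label{app}

The field $\K$ is ordered by the sign of the leading coefficient, and it is real closed. If $|f|\leq C|f'|$ with $C$ real, then $v(f)\geq v(f')$. By Neumann's lemma, elements of $\m$ can be substituted into any real formal power series; see \cite{Neu,DMM}. Each exponent then receives only finitely many contributions. Consequently, substitution respects products and composition, and Taylor's formula and the chain rule for $\theta$ hold.

\begin{theo}[{\cite[Chapters 2 and 5]{BCR}}]
\begin{enumerate}
\item A first-order formula in the language of ordered fields, with real parameters and one free variable, holds at $s\in\K$ if and only if it holds in $\R$ for all small $s>0$. We call this the transfer principle.
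\item A polynomial over $\K$ attains its minimum on every nonempty closed and bounded semialgebraic subset of $\K^d$.
\item The germ at $0^+$ of a real semialgebraic function is given by a convergent Puiseux series. This series is the value at $s$ of the extension of the function to $\K$.
\end{enumerate}
\end{theo}

\begin{theo}[Hukuhara--Turrittin; see {\cite[Chapter 3]{PS}}]\label{turrittin}
Let $\hat A$ be a $d\times d$ matrix over $\C((\tau))$. There are $e\geq1$ and $\hat S\in GL_d(\C((\tau^{1/e})))$ such that $\hat S^{-1}\hat A\hat S-\hat S^{-1}\theta\hat S$ is the sum of a constant matrix and a diagonal matrix of polynomials in $\tau^{-1/e}$ without constant term.
\end{theo}

\begin{theo}[Maillet's theorem for systems; see \cite{RS,Bra}]\label{maillet}
Let $\Phi$ be holomorphic near the origin, and let $\sum_{j\geq1}X_j\tau^j$ be a formal solution of $\tau^p\theta X=\Phi(\tau,X)$. Then $|X_j|\leq C^{j+1}j!^{\beta-1}$ for some $C$ and some $\beta>1$.
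\end{theo}

Gevrey classes are stable under products, differentiation and composition with analytic maps. We also use the following facts.

\begin{prop}\label{gevrey}
Let $\beta>1$.
\begin{enumerate}
\item {\rm\cite{Bru}} A series $\sum X_j\tau^j$ with $|X_j|\leq C^{j+1}j!^{\beta-1}$ is the Taylor series of a $\beta$-Gevrey function.
\item {\rm\cite[Appendix A]{Sto}} A $\beta$-Gevrey function which is flat at $0$ is $O(\exp(-c\tau^{-1/(\beta-1)}))$ for some $c>0$.
\item {\rm\cite{Gor}} Let $f$ be smooth on a compact interval of length $l$, and let $M_j=\sup|f^{(j)}|$. There is an absolute constant $C$ such that, for all $j\geq1$,
$$M_j\leq C^j\max\big(\sqrt{M_0M_{2j}},\ j!\,l^{-j}M_0\big).$$
\end{enumerate}
\end{prop}

\end{document}
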